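\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Ld}{\mathrm{L}}
\newcommand{\tr}{\operatorname{tr}}

\title{Large $N$ limit of the Yang--Mills measure on compact surfaces:\\ positive solutions of the Makeenko--Migdal equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines all continuous, positive definite solutions of the Makeenko--Migdal equations on the plane and on every closed orientable surface of genus at least $1$. No boundary condition is imposed, whereas earlier uniqueness theorems prescribe data on an infinite family of loops. The solutions form a single one-parameter family, obtained from the planar master field on the universal cover by adding a constant abelian curvature. The master field is the only real-valued one. We deduce that under the Yang--Mills measure on these closed surfaces, for all classical compact groups, the probability that a Wilson loop deviates from the master field decays exponentially at speed $N^2$. This strengthens the convergence conjectured by Dahlqvist and Lemoine, which Dahlqvist recently proved for unitary groups by representation theory. Our main tools are a martingale attached to a simple loop that travels around the surface forever, and a tower of finite covers.
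\end{abstract}

\section{Introduction}

The Yang--Mills measure on a surface $\Sigma$, with compact structure group $G$, attaches to each rectifiable loop $\ell$ a random element $H_\ell$ of $G$, its holonomy \cite{Lev10}. When $G=G_N$ is a classical matrix group, the normalised traces $W_\ell=\tr H_\ell$ are the \emph{Wilson loops}. Their limit as $N\to\infty$, whose mathematical study was proposed by Singer \cite{Sin}, is the \emph{master field}. Makeenko and Migdal \cite{MM} found a closed system of equations for this limit and put it forward as a reformulation of the theory at $N=\infty$. The question addressed here is whether these equations determine the master field.

\vspace{0.5em}

The master field on the plane was constructed in \cite{Xu,AS,Lev17}. The equations were proved on the plane in \cite{Lev17} and on compact surfaces in \cite{DGHK}. Taken alone they have many solutions, and the known uniqueness theorems complete them with infinitely many boundary conditions. L\'evy \cite{Lev17} prescribes the derivatives in the areas of the faces adjacent to the unbounded face. Hall \cite{Hall} and Dahlqvist and Norris \cite{DN} prescribe the values on simple loops and their powers. On closed surfaces of positive genus, Dahlqvist and Lemoine \cite{DL2} prescribe the values on loops in a fundamental domain and on closed geodesics decorated with nested curls.

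The boundary values must then be found by other means. This was done in \cite{DL1,DL2} for the torus, and a formula was conjectured in \cite{DL2} for higher genus. Dahlqvist \cite{Dah} has since proved this conjecture for $\mathrm U(N)$ and $\mathrm{SU}(N)$, by a character expansion that builds on work of Magee \cite{Mag1,Mag2} and L\'evy \cite{Lev26}.

\vspace{0.5em}

Any limit of Wilson loops has one further property: it is positive definite. The numerical bootstrap of lattice gauge theories \cite{AK,KZ} rests on the expectation that positivity can take the place of boundary conditions. We prove that it does so in the two-dimensional continuum theory, on the plane and on every closed orientable surface other than the sphere.

\vspace{0.5em}

The rest of the introduction states the results and explains the strategy. Section \ref{sec:MM} puts the equations in a form adapted to positivity. Section \ref{sec:avg} contains the main technical result, Theorem \ref{thm:collar}. Section \ref{sec:proof} proves the classification, and Section \ref{sec:conc} applies it to the Yang--Mills measure. An appendix relates our form of the equations to the usual one.

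\subsection{Makeenko--Migdal equations and master field, statement of results}

Let $\Sigma$ be a connected oriented Riemannian surface with area form $\omega$, and $\Ld(\Sigma)$ its set of rectifiable loops. Loops \emph{converge} if suitable parametrisations converge uniformly and their lengths converge. This notion does not depend on the metric \cite[Section 1.2]{Lev10}. Concatenation is written from left to right.

\begin{dfn}
A \emph{state} on $\Sigma$ is a continuous function $\Phi:\Ld(\Sigma)\to\C$ with the following properties.
\begin{enumerate}
\item It equals $1$ on constant loops, and is unchanged by moving the base point along the loop or by erasing a backtrack $\gamma\gamma^{-1}$.
\item For all loops $\ell_1,\dots,\ell_n$ with a common base point, the matrix $(\Phi(\ell_i^{-1}\ell_j))_{i,j}$ is positive semidefinite.
\end{enumerate}
\end{dfn}

A loop is \emph{regular} if it is a smooth immersion whose multiple points are transverse double points, called \emph{crossings}. Reconnecting the two strands at a crossing $v$, in the way that respects their orientations, splits $\ell$ into two loops. We write $\ell^{v,+}$ for the one lying on the left at $v$, and $\ell^{v,-}$ for the other. For a figure eight, $\ell^{v,+}$ is the anticlockwise lobe.

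A \emph{deformation} is a smooth family $(\ell_t)_{0\le t\le1}$ of regular loops. An arc or sub-loop $\gamma_t$ of $\ell_t$ sweeps signed area at the rate
\[
\dot A(\gamma_t)=\int\omega(\partial_t\gamma_t,\partial_s\gamma_t)\,ds .
\]
The deformation is \emph{exact} if $\dot A(\ell_t)=0$ for all $t$.

\begin{dfn}
A state $\Phi$ is a \emph{solution} of the Makeenko--Migdal equations if, for every exact deformation,
\begin{equation}\label{eq:MM}
\Phi(\ell_1)-\Phi(\ell_0)=-\int_0^1\sum_{v}\dot A(\ell_t^{v,+})\,\Phi(\ell_t^{v,+})\,\Phi(\ell_t^{v,-})\,dt,
\end{equation}
where $v$ runs over the crossings.
\end{dfn}

The usual equations, written with derivatives in the areas of faces, imply \eqref{eq:MM}; see the appendix. We do not assume that $\Phi$ is a function of face areas, nor that it is differentiable in any other direction.

Let $\Phi_{\R^2}$ be the planar master field, normalised so that a simple loop enclosing an area $a$ has value $e^{-a/2}$. Let $A(\ell)=\int_\ell x\,dy$ be the algebraic area of a planar loop. For the surfaces below, the universal cover is a plane of infinite area, which we identify with $\R^2$ by a diffeomorphism preserving area and orientation \cite{GS}. For $\theta\in\R$, set
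\begin{equation}\label{eq:Phitheta}
\Phi_\Sigma^\theta(\ell)=\begin{cases}e^{i\theta A(\tilde\ell)}\,\Phi_{\R^2}(\tilde\ell)&\text{if $\ell$ is contractible, with lift $\tilde\ell$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
By area invariance of $\Phi_{\R^2}$, this depends neither on the lift nor on the identification. The function $\Phi^0_\Sigma$ is the master field of \cite{DL2,Dah}.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a closed oriented surface of genus $g\ge1$, the Euclidean plane or the hyperbolic disc. The solutions of the Makeenko--Migdal equations on $\Sigma$ are exactly the functions $\Phi^\theta_\Sigma$, $\theta\in\R$. In particular, the master field is the only real-valued solution.
\end{thm}

Thus the area law for simple loops, the vanishing on non-contractible loops and the role of the universal cover all follow from the equations and positivity. The remaining parameter $\theta$ is the curvature of a constant abelian field, which the equations cannot detect.

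Because there are no boundary conditions to check, the theorem applies to every configuration that the Yang--Mills measure charges on the exponential scale. This gives our second result. Let $G_N$ be one of the series $\mathrm U(N)$, $\mathrm{SU}(N)$, $\mathrm{SO}(N)$, $\mathrm{Sp}(N)$, with the invariant metric used in \cite{DL1,DL2}, and let $\Pb_N$ be the Yang--Mills measure.

\begin{thm}\label{thm:conc}
Let $\Sigma$ be a closed oriented surface of genus $g\ge1$. For every $\ell\in\Ld(\Sigma)$ and $\varepsilon>0$, there is $c>0$ such that, for all large $N$,
\[
\Pb_N\big(|W_\ell-\Phi^0_\Sigma(\ell)|\ge\varepsilon\big)\le e^{-cN^2}.
\]
\end{thm}

This contains the convergence in probability proved on these surfaces in \cite{DL2,Dah}. It also gives almost sure convergence, and shows that the master field is unchanged by any reweighting of $\Pb_N$ with density at most $e^{o(N^2)}$. The only input from representation theory is the boundedness in $N$ of the partition function \cite{DL1}.

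\begin{rmk}
Positivity is needed, since \eqref{eq:Phitheta} satisfies \eqref{eq:MM} for all complex $\theta$. In the planar case, infinite area is needed too: the spherical master field of \cite{DN}, restricted to a disc, is a real solution different from the planar one. We do not classify the solutions on the sphere, and the constant $c$ in Theorem \ref{thm:conc} is not explicit.
\end{rmk}

\subsection{Strategy of proof via lassos and covers}

By positivity, loops are unitaries in a tracial von Neumann algebra. Given a simple loop $\alpha$, we project a small lasso on its right onto the commutant of $\alpha$. The result plays the role of the drift of the holonomy as $\alpha$ moves to the right. The equations show that it is a martingale in the position of $\alpha$, as the drift of a Doob transform would be.

A circle in the plane can be pushed to the right forever, and so can a non-separating loop on a closed surface. The martingale is bounded, so its increments tend to $0$. On the other hand, the equations force two almost equal elements supported in disjoint regions to be almost scalar. The drift is therefore a scalar.

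From this we deduce that $\Phi$ vanishes on loops with non-zero homology. That is precisely what is needed for $\Phi$ to lift to a solution on an abelian cover. Repeating the argument along a tower of covers disposes of all non-contractible loops, and leaves a problem on the plane.

\vspace{0.5em}

Several ingredients have antecedents. Exact deformations are the Makeenko--Migdal deformations of \cite{Lev17,DL2}. The remark that a loop with non-zero homology always splits off another such loop drives an induction in \cite{DL2}. The picture of a drift along a cylinder comes from the hydrodynamics of \cite{GM}. Corollary \ref{cor:decor} is modelled on Voiculescu's liberation gradient \cite{Voi} and on Dabrowski's proof that finite free Fisher information implies factoriality \cite{Dab}. The last induction of Section \ref{sec:plane} is a variant of those in \cite{Lev17,Hall}. That limit points of a matrix model satisfy its loop equations without a priori concentration was used in \cite{GMS}.

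\section{Loops, lassos and Makeenko--Migdal equations}\label{sec:MM}

We use two standard general position facts. Regular loops are dense in $\Ld(\Sigma)$. By Thom's transversality theorem, a generic one-parameter family of immersed curves has only transverse double points, except at finitely many times.

\subsection{The algebra of a state}

Fix a state $\Phi$ and a point $x$. Loops based at $x$, modulo backtracks, form a group on which $\Phi$ is central and positive definite. The GNS construction gives a von Neumann algebra $M_x$ with a faithful trace, still denoted by $\Phi$. Each loop defines a unitary of $M_x$, which we denote by the same letter. We write $\|X\|_2=\Phi(X^*X)^{1/2}$.

We have $\Phi(\ell^{-1})=\overline{\Phi(\ell)}$, and converging loops based at $x$ converge for $\|\cdot\|_2$. Conjugation by a path identifies the algebras at its two ends. For a unitary $u\in M_x$, the mean ergodic theorem gives
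\begin{equation}\label{eq:erg}
P_u(X)=\lim_{K\to\infty}\frac1K\sum_{k=1}^Ku^kXu^{-k}\qquad\text{for }\|\cdot\|_2,
\end{equation}
where $P_u=P_{u^{-1}}$ is the orthogonal projection onto the commutant of $u$.

\subsection{Invariance, covers and existence}

Boundaries of discs are always positively oriented, and $|D|$ is the area of $D$.

\begin{lem}\label{lem:inv}
Let $\Phi$ be a solution.
\begin{enumerate}
\item It is invariant under Hamiltonian diffeomorphisms.
\item There is a continuous function $\phi$ with $\phi(0)=1$ such that $\Phi(\partial D)=\phi(|D|)$ for every smooth closed disc $D$.
\end{enumerate}
\end{lem}

\begin{proof}
Along a Hamiltonian isotopy, $\dot A$ is the integral of an exact form, so it vanishes on every sub-loop. Point 1 follows from \eqref{eq:MM} for regular loops, and by density for all loops. By Moser's argument \cite{Mos}, two discs of equal area are joined by a family of discs of constant area. Their boundaries form an exact deformation without crossings, which gives point 2.
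\end{proof}

A \emph{lasso} of area $a$ based at $x$ is a loop $\sigma\,\partial D\,\sigma^{-1}$, where $D$ is a smooth closed disc of area $a$ and the \emph{tail} $\sigma$ is a simple piecewise smooth path from $x$, meeting $D$ only at its endpoint. Every lasso $\lambda$ of area at most $a$ satisfies
\begin{equation}\label{eq:eps}
\|\lambda-1\|_2\le\epsilon(a):=\sup_{s\le a}\big(2-2\Re\phi(s)\big)^{1/2},\qquad\text{and}\qquad\lim_{a\to0}\epsilon(a)=0 .
\end{equation}

\begin{lem}\label{lem:cover}
Let $p:\Sigma'\to\Sigma$ be a normal covering. Let $\Phi$ be a solution on $\Sigma$ that vanishes on every loop whose lifts are not closed. Then $\ell\mapsto\Phi(p\circ\ell)$ is a solution on $\Sigma'$.
\end{lem}

\begin{proof}
This function is clearly a state. Let $(\ell_t)$ be an exact deformation in $\Sigma'$. By continuity, we may perturb it among exact deformations so that $p\circ\ell_t$ is regular for all but finitely many $t$. Transversality applies within this class, because exactness is a single condition at each time, which can be met by adjusting the loop away from any three given points.

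Apply \eqref{eq:MM} to $p\circ\ell_t$ between the exceptional times. At a crossing that does not come from a crossing of $\ell_t$, each sub-loop lifts to an arc of $\ell_t$ with distinct endpoints, so the corresponding term vanishes. The other terms are those of \eqref{eq:MM} for $\ell_t$. Continuity allows us to add up the intervals.
\end{proof}

\begin{lem}\label{lem:exist}
For $\Sigma$ as in Theorem \ref{thm:main}, each $\Phi^\theta_\Sigma$ is a solution.
\end{lem}

\begin{proof}
For $\theta=0$ this is essentially in \cite{DL2}. By \cite{Lev17}, $\Phi_{\R^2}$ is a state satisfying the usual equations, hence \eqref{eq:MM}. The algebraic area is continuous, additive under concatenation and constant along exact deformations. So $e^{i\theta A}\Phi_{\R^2}$ is a solution on the plane.

A positive definite function on a subgroup remains positive definite when extended by zero, so $\Phi_\Sigma^\theta$ is a state. If $\ell$ is not contractible, one sub-loop at each crossing is not contractible, and both sides of \eqref{eq:MM} vanish. If $\ell$ is contractible, the crossings with contractible sub-loops are those of $\tilde\ell$, and \eqref{eq:MM} is the planar equation.
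\end{proof}

\subsection{Moving area between two lassos}

From now until the end of Section \ref{sec:proof}, $\Phi$ is a solution.

A \emph{dumbbell} of size $a$ consists of two disjoint smooth closed discs $D,D'$ of area $a$, a simple piecewise smooth path $\beta$ from $\partial D$ to $\partial D'$ that is otherwise disjoint from them, and an interior point $x$ of $\beta$. Shrink the discs smoothly to the endpoints of $\beta$, through discs $D_s\subset D$ and $D'_s\subset D'$ of area $s\le a$ attached to these endpoints. Let $g_s$ and $g'_s$ be the lassos around $D_s$ and $D'_s$, based at $x$, with tails along $\beta$.

A piecewise smooth loop $\ell$ based at $x$ is \emph{adapted} if it avoids $D\cup D'$ and meets $\beta$ at finitely many times. We regard it as starting and ending just to the right of $\beta$. So if it leaves $x$ on the left, it crosses $\beta$ at its initial time, and likewise at its final time if it returns from the left.

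For each time $\tau$ at which $\ell$ crosses $\beta$, write $\ell=\ell'_\tau\ell''_\tau$ for the splitting at that time, and $\beta_\tau$ for the path along $\beta$ from $x$ to $\ell(\tau)$. Set $\varepsilon_\tau=1$ if $\ell$ crosses from right to left, and $\varepsilon_\tau=-1$ otherwise.

\begin{prop}\label{prop:transport}
For every adapted loop $\ell$,
\begin{equation}\label{eq:transport}
\Phi(g'_a\ell)-\Phi(g_a\ell)=\sum_\tau\varepsilon_\tau\int_0^a\Phi\big(g_{a-s}\,\ell'_\tau\,\beta_\tau^{-1}\big)\,\Phi\big(g'_s\,\beta_\tau\,\ell''_\tau\big)\,ds .
\end{equation}
\end{prop}

\begin{proof}
Thicken $\beta$ into a thin band. The union of $D_{a-s}$, the band and $D'_s$ is a disc. Its boundary, based near $x$ on the right side of the band, approximates $g'_sg_{a-s}$. Concatenate it with $\ell$, round the corners and perturb to a regular loop. Do this so that $\ell$ crosses the left side of the band once for each $\tau$, and does not meet that side otherwise. After an adjustment of the two areas that vanishes with the width of the band, we obtain an exact deformation, for $s$ in any given compact subinterval of $(0,a)$.

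Only two arcs move. The one around $D$ has $\dot A=-1$ and the one around $D'$ has $\dot A=1$. A crossing therefore contributes to \eqref{eq:MM} only if it puts these arcs in different sub-loops. This happens exactly when one of its strands is the left side of the band, which runs from $D'$ to $D$.

At the crossing associated with $\tau$, the two sub-loops approximate, up to conjugation, $g_{a-s}\ell'_\tau\beta_\tau^{-1}$ and $g'_s\beta_\tau\ell''_\tau$. The first is the left one exactly when $\varepsilon_\tau=1$, so the left one has $\dot A=-\varepsilon_\tau$. Now let the approximation error tend to $0$ and the subinterval increase to $(0,a)$.
\end{proof}

\begin{coro}\label{cor:decor}
Let $X,Y\in M_x$ have operator norm at most $1$. Assume that both are linear combinations of adapted loops meeting $\beta$ only at their endpoints. Assume that the loops in $X$ leave and return on the left of $\beta$, and those in $Y$ on the right. Then
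\[
|\Phi(XY)-\Phi(X)\Phi(Y)|\le\frac1a\|XY-YX\|_2+4\epsilon(a).
\]
\end{coro}

\begin{proof}
If $X$ and $Y$ are single loops, then $XY$ and $YX$ each cross $\beta$ twice, at $x$, and \eqref{eq:transport} gives
\begin{align*}
\Phi\big((g'_a-g_a)XY\big)&=\int_0^a\big[\Phi(g_{a-s})\Phi(g'_sXY)-\Phi(g_{a-s}X)\Phi(g'_sY)\big]\,ds,\\
\Phi\big((g'_a-g_a)YX\big)&=\int_0^a\big[\Phi(g_{a-s}Y)\Phi(g'_sX)-\Phi(g_{a-s}YX)\Phi(g'_s)\big]\,ds .
\end{align*}
These identities extend by bilinearity. Subtract them. The left-hand side has modulus at most $2\|XY-YX\|_2$. By \eqref{eq:eps}, replacing all lassos by $1$ changes the right-hand side by at most $8a\epsilon(a)$, and turns it into $2a\big(\Phi(XY)-\Phi(X)\Phi(Y)\big)$.
\end{proof}

\section{Averaging lassos along a simple loop}\label{sec:avg}

Let $\alpha$ be a smooth simple loop based at $x$, and write $u\in M_x$ for the corresponding unitary. A lasso is \emph{on the right} of $\alpha$ if it is based at $x$, leaves $\alpha$ towards the right and does not meet $\alpha$ elsewhere. Lassos on the left are defined likewise.

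\subsection{Spectrum and commutant of a simple loop}

Take a small dumbbell whose path crosses $\alpha$ at $x$ from left to right, and which does not meet $\alpha$ elsewhere. For $k\ge1$, Proposition \ref{prop:transport} applied to $\alpha^k$ reads
\begin{equation}\label{eq:powers}
\Phi(g'_au^k)-\Phi(g_au^k)=\sum_{j=0}^{k-1}\int_0^a\Phi(g_{a-s}u^j)\,\Phi(g'_su^{k-j})\,ds .
\end{equation}

\begin{lem}\label{lem:diffuse}
The spectral measure $\mu$ of $u$ has no atom. Consequently, for every $Y\in M_x$,
\[
\frac1K\sum_{k=1}^K|\Phi(u^{-k}Y)|\underset{K\to\infty}{\longrightarrow}0 .
\]
\end{lem}

\begin{proof}
Set $c_k=\frac1k\sum_{j=0}^{k-1}\Phi(u^j)\Phi(u^{k-j})$. By \eqref{eq:powers} and \eqref{eq:eps}, $|c_k|\le\frac2{ka}+2\epsilon(a)$ for all small $a$. Hence $c_k\to0$. By dominated convergence,
\[
c_k=\iint\frac1k\sum_{j=0}^{k-1}w^jz^{k-j}\,\mu(dw)\mu(dz)=\sum_w\mu(\{w\})^2w^k+o(1).
\]
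The last sum has mean square $\sum_w\mu(\{w\})^4$ over $k$, so there is no atom. The numbers $\Phi(u^{-k}Y)$ are the Fourier coefficients of a measure absolutely continuous with respect to $\mu$, and Wiener's lemma gives the second claim.
\end{proof}

\begin{lem}\label{lem:two}
Let $\lambda,\lambda'$ be lassos of the same area on the right of $\alpha$, whose discs and tails are disjoint except at $x$. Then $P_u(\lambda)=P_u(\lambda')$.
\end{lem}

\begin{proof}
The two lassos form a dumbbell, whose path $\beta$ touches $\alpha$ at $x$ without crossing it. Exchanging the lassos if necessary, we may assume that $\alpha$ lies on the right of $\beta$.

Let $Y$ be an adapted loop, and apply \eqref{eq:transport} to $\alpha^{-k}Y\alpha^k$. All crossings occur while this loop runs through $Y$. Each $\ell'_\tau$ is therefore $\alpha^{-k}$ followed by an initial part of $Y$, and
\[
\big|\Phi\big(u^k(\lambda'-\lambda)u^{-k}Y\big)\big|\le\sum_\tau\int_0^a|\Phi(u^{-k}Y_{\tau,s})|\,ds ,
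\]
where neither the finite index set nor the unitaries $Y_{\tau,s}$ depend on $k$. Averaging over $k$, we get $\Phi(P_u(\lambda'-\lambda)Y)=0$ from \eqref{eq:erg} and Lemma \ref{lem:diffuse}.

Both $\lambda^{-1}$ and $\lambda'^{-1}$ are limits of adapted loops: enlarge the disc slightly and displace the tail. Hence $\|P_u(\lambda'-\lambda)\|_2^2=\Phi\big(P_u(\lambda'-\lambda)(\lambda'-\lambda)^*\big)=0$.
\end{proof}

Let $\T=\R/\Z$. A \emph{collar} of $\alpha$ of width $b$ is an embedding $\iota:[0,b]\times\T\to\Sigma$ with $\iota^*\omega=dt\wedge dy$ and $\iota(0,\cdot)=\alpha$. It lies on the right of $\alpha$. A lasso is \emph{in the collar} if it is on the right of $\alpha$ and lies, disc included, in $\iota([0,b)\times\T)$.

\begin{lem}\label{lem:twist}
Let $\lambda$ be a lasso in a collar of $\alpha$, and $Y$ a loop based at $x$ that avoids the interior of the collar. Then $\Phi(\lambda Y)=\Phi(P_u(\lambda)Y)$.
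\end{lem}

\begin{proof}
Let $\lambda$ lie in $\{t\le b'\}$, with $b'<b$. For small $\delta$, choose $H(t)$ compactly supported in $(0,b)$, such that $H'$ is non-decreasing on $[0,\delta]$ and equals $1$ on $[\delta,b']$. The map $\psi(t,y)=(t,y+H'(t))$, extended by the identity, is a Hamiltonian diffeomorphism of $\Sigma$ that fixes $Y$. As $\delta\to0$, $\psi\circ\lambda$ converges to $\alpha\lambda\alpha^{-1}$.

By Lemma \ref{lem:inv}, $\Phi(\lambda Y)=\Phi(u\lambda u^{-1}Y)$. The loops $\alpha^{-k}Y\alpha^k$ satisfy the same assumption as $Y$, so by induction $\Phi(\lambda Y)=\Phi(u^k\lambda u^{-k}Y)$ for all $k\ge0$. Average over $k$.
\end{proof}

\subsection{Infinite collars}

An \emph{infinite collar} of $\alpha$, of step $b$, is an immersion $\iota:[0,\infty)\times\T\to\Sigma$ with $\iota^*\omega=dt\wedge dy$ and $\iota(0,\cdot)=\alpha$, which is injective on every strip $[t,t+3b]\times\T$. It may pass over the same part of $\Sigma$ infinitely often.

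\begin{thm}\label{thm:collar}
Assume that $\alpha$ has an infinite collar of step $b$. Then every lasso $\lambda$ of area $a$ in the collar $\iota|_{[0,b]\times\T}$ satisfies $P_u(\lambda)=\phi(a)\,1$.
\end{thm}

\begin{proof}
Set $\alpha_n=\iota(nb,\cdot)$ and $B_n=\iota([nb,(n+1)b]\times\T)$. Any three consecutive annuli $B_n$ form an embedded annulus. Let $x_0=x$ and $\lambda_0=\lambda$. Choose inductively a simple path $\sigma_n$ across $B_n$, from $x_n$ to a point $x_{n+1}$ of $\alpha_{n+1}$, which meets the tail and disc of $\lambda_n$ only at $x_n$, and then a lasso $\lambda_{n+1}$ of area $a$ in the collar $B_{n+1}$, based at $x_{n+1}$.

Identify the algebras at all points of the paths $\sigma_n$ by conjugating along these paths. Let $u_n$ be the unitary given by $\alpha_n$, and set
\[
z_n=P_{u_n}(\lambda_n).
\]
Then $\|z_n\|\le1$ and $\Phi(z_n)=\phi(a)$. By \eqref{eq:erg}, $z_n$ is a limit of convex combinations of loops in $B_n$.

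\vspace{0.5em}
\noindent\textbf{Step 1: orthogonal increments.} The lasso $\sigma_n\lambda_{n+1}\sigma_n^{-1}$ is on the right of $\alpha_n$ and is disjoint from $\lambda_n$ except at $x_n$. Lemma \ref{lem:two} gives $P_{u_n}(\lambda_{n+1})=z_n$. Loops in $B_n$ avoid the interior of $B_{n+1}$, so Lemma \ref{lem:twist} gives
\[
\Phi(z_{n+1}z_n^*)=\Phi(\lambda_{n+1}z_n^*)=\Phi\big(P_{u_n}(\lambda_{n+1})z_n^*\big)=\|z_n\|_2^2 .
\]
Therefore $\|z_{n+1}-z_n\|_2^2=\|z_{n+1}\|_2^2-\|z_n\|_2^2$. The bounded sequence
\[
V_n=\|z_n-\phi(a)\|_2^2=\|z_n\|_2^2-|\phi(a)|^2
\]
is thus non-decreasing, and $\delta_n:=\|z_{n+2}-z_n\|_2$ tends to $0$.

\vspace{0.5em}
\noindent\textbf{Step 2: decorrelation.} Fix $a'<b/2$. The interior of $B_{n+1}\setminus\sigma_{n+1}$ is an open disc of area $b$. So there is a dumbbell of size $a'$ inside $B_{n+1}$ that meets $\sigma_{n+1}$ only at its marked point, transversally. Orient it so that $\sigma_{n+1}$ crosses it from left to right.

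Let $X_n$ be the real part of $z_n$. Corollary \ref{cor:decor} applies to the real parts of the averages \eqref{eq:erg} approximating $z_n$ and $z_{n+2}$, hence to $X_n$ and $X_{n+2}$. Since $\|[X_n,X_{n+2}]\|_2=\|[X_n,X_{n+2}-X_n]\|_2\le2\delta_n$ and $\Phi(X_{n+2})=\Phi(X_n)$, we obtain
\[
\Phi(X_n^2)-\Phi(X_n)^2\le\delta_n+\frac{2\delta_n}{a'}+4\epsilon(a').
\]
The same bound holds for the imaginary part. Hence $\limsup_nV_n\le8\epsilon(a')$ for every small $a'$, so that $V_n\to0$. As $V_n$ is non-decreasing, $V_0=0$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

In the first two subsections, $\Sigma$ is closed of genus $g\ge1$.

\subsection{Non-null homology loops}

\begin{lem}\label{lem:nonsep}
Let $\alpha$ be a smooth non-separating simple loop. It has a neighbourhood in which every lasso $\lambda$ of area $a$, on either side of $\alpha$, satisfies $P_u(\lambda)=\phi(a)\,1$. Moreover, $\Phi(u^k)=0$ for all $k\neq0$.
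\end{lem}

\begin{proof}
As $\alpha$ is non-zero in real homology, there is a closed $1$-form $\vartheta$ on $\Sigma$ with $\alpha^*\vartheta=dy$. Define a vector field $V$ by $\omega(V,\cdot)=\vartheta$. It is transverse to $\alpha$, and its flow $\psi_t$ preserves $\vartheta$. Hence $\iota(t,y)=\psi_t(\alpha(y))$ satisfies $\iota^*\omega=dt\wedge dy$. For small $b$, the map $\iota$ is injective on $[0,3b]\times\T$. It is then injective on every strip of that width, because $\iota(t+s,y)=\psi_t(\iota(s,y))$.

So $\alpha$ has an infinite collar, and so does $\alpha^{-1}$. Theorem \ref{thm:collar} gives the first claim. In particular, $\Phi(\lambda u^j)=\phi(a)\Phi(u^j)$ for all such lassos and all $j\in\Z$. Equation \eqref{eq:powers} becomes
\[
0=\Big(\int_0^a\phi(a-s)\phi(s)\,ds\Big)\sum_{j=0}^{k-1}\Phi(u^j)\Phi(u^{k-j}).
\]
The integral is non-zero for small $a$, and the second claim follows by induction on $k\ge1$ and complex conjugation.
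\end{proof}

\begin{prop}\label{prop:homology}
If $\ell$ is non-zero in $H_1(\Sigma;\Z)$, then $\Phi(\ell)=0$.
\end{prop}

\begin{proof}
Such a loop has non-zero intersection number with some non-separating simple loop. By density, it is enough to prove the following by induction on $n\ge1$.

\begin{quote}
If a piecewise smooth loop $\ell$ meets a smooth non-separating simple loop $\alpha$ transversally $n$ times, with non-zero intersection number, then $\Phi(\ell)=0$.
\end{quote}

By continuity, we may assume that $\ell$ is regular with no crossing on $\alpha$. Choose an annulus $B$ around $\alpha$, inside the neighbourhood of Lemma \ref{lem:nonsep}. Take it so thin that $\ell\cap B$ consists of $n$ disjoint arcs, transverse to the circles parallel to $\alpha$. Base $\ell$ and $\alpha$ at a common point $x$, and orient $\alpha$ so that $\ell$ crosses it there from left to right. Inside $B$, fix lassos $\lambda$ on the left of $\alpha$ and $\lambda'$ on its right, of the same small area $a$, meeting $\ell$ only at $x$. Shrink them to lassos $\lambda_s,\lambda'_s$ of area $s$.

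Let $m\ge1$. Consider the path that follows the tail of $\lambda$ back to $x$, runs $2m$ times along $\alpha$, and then follows the tail of $\lambda'$. Perturb it into a simple spiral $\beta$, which drifts from left to right and passes through $x$ after $m$ turns. With the two discs, this forms a dumbbell to which $\ell$ is adapted. As the pitch of the spiral tends to $0$,
\[
g_s\to u^{-m}\lambda_su^m\qquad\text{and}\qquad g'_s\to u^m\lambda'_su^{-m}.
\]
There are three kinds of terms in \eqref{eq:transport}.

\begin{enumerate}
\item \emph{The crossing lies on one of the $n-1$ arcs that do not contain $x$.} Both loops in the term leave $B$, and together they meet $\partial B$ exactly $2n$ times. So each meets $\partial B$ at most $2n-2$ times, and meets one of the two circles of $\partial B$ at most $n-1$ times. Their homology classes add up to that of $\ell$, so one of them has non-zero intersection number with these circles. The term vanishes by the induction hypothesis.

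\item \emph{The crossing lies on the arc containing $x$, but not at $x$.} As the pitch tends to $0$, one of $\ell'_\tau,\ell''_\tau$ shrinks to a point, while $\beta_\tau\to\alpha^j$ for some $j\ne0$. One factor of the term then tends to $\Phi(\lambda_{a-s}u^{-j})$ or to $\Phi(\lambda'_su^j)$. Both vanish by Lemma \ref{lem:nonsep}.

\item \emph{The crossing is at $x$.} The loop $\ell$ leaves on the right of $\beta$ and returns from the left. This gives one term, with $\ell'_\tau=\ell$ and $\varepsilon_\tau=-1$.
\end{enumerate}
In the limit of zero pitch, we are left with
\[
\Phi(u^m\lambda'u^{-m}\ell)-\Phi(u^{-m}\lambda u^m\ell)=-\int_0^a\Phi(u^{-m}\lambda_{a-s}u^m\ell)\,\phi(s)\,ds .
\]
Average over $m$. By \eqref{eq:erg} and Lemma \ref{lem:nonsep}, both terms on the left give $\phi(a)\Phi(\ell)$, and we get
\[
0=-\Phi(\ell)\int_0^a\phi(a-s)\phi(s)\,ds .
\]
For small $a$, this forces $\Phi(\ell)=0$.
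\end{proof}

\subsection{Null homology loops}

\begin{prop}\label{prop:tower}
If $\ell$ is not contractible, then $\Phi(\ell)=0$.
\end{prop}

\begin{proof}
Let $\Gamma_0=\pi_1(\Sigma)$, and let $\Gamma_{k+1}$ be the kernel of the map $\Gamma_k\to H_1(\Gamma_k;\Z/2\Z)$. These subgroups have finite index. They define a tower of closed surfaces $\Sigma_k$ of positive genus, each a normal cover of the previous one. Let $\Phi_k$ be the pull-back of $\Phi$ to $\Sigma_k$.

Assume that $\Phi_k$ is a solution. A loop of $\Sigma_k$ whose lifts to $\Sigma_{k+1}$ are not closed has non-zero homology, so $\Phi_k$ vanishes on it by Proposition \ref{prop:homology}. By Lemma \ref{lem:cover}, $\Phi_{k+1}$ is a solution. Thus all $\Phi_k$ are solutions, and $\Phi$ vanishes on every loop whose class lies in some $\Gamma_k\setminus\Gamma_{k+1}$.

It remains to see that $\bigcap_k\Gamma_k=\{1\}$. Every non-trivial element of $\Gamma_0$ survives in a quotient that is a finite $2$-group. This is clear for $g=1$. For $g\ge2$, it holds because $\Gamma_0$ is residually free \cite{Bau} and free groups have this property. In a finite $2$-group, the image of $\Gamma_k$ lies in the $k$-th term of the Frattini series, which is trivial for large $k$.
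\end{proof}

By Lemma \ref{lem:cover}, $\Phi$ now lifts to a solution on the universal cover. In view of Lemma \ref{lem:exist}, the following proposition completes the proof of Theorem \ref{thm:main}.

\subsection{Contractible loops}\label{sec:plane}

\begin{prop}
Every solution on $\R^2$ equals $\Phi^\theta_{\R^2}$ for some $\theta\in\R$.
\end{prop}

\begin{proof}
\textbf{Step 1: lassos outside a circle.} In polar coordinates, an anticlockwise circle has an infinite collar of any step. Theorem \ref{thm:collar} and Lemma \ref{lem:twist} show that
\begin{equation}\label{eq:outer}
\Phi(\lambda Y)=\phi(a)\,\Phi(Y)
\end{equation}
whenever $\lambda$ is a lasso of area $a$ outside the circle and $Y$ is a loop in the closed disc that it bounds, both based at the same point of the circle. By continuity, this also holds when the tail is reduced to a point.

\vspace{0.5em}
\noindent\textbf{Step 2: simple loops.} Take two discs of areas $a$ and $a'$, tangent to a large circle at the same point, one from outside and one from inside. The concatenation of their boundaries is a limit of boundaries of discs of area $a+a'$. Hence \eqref{eq:outer} gives $\phi(a+a')=\phi(a)\phi(a')$, and $\phi(a)=e^{ca}$ for some $c\in\C$.

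Next take a figure eight with two lobes of area $a$, the anticlockwise lobe outside the circle and the other inside. Its value is $|\phi(a)|^2$ by \eqref{eq:outer}. Shrinking it by homotheties is an exact deformation, so \eqref{eq:MM} gives
\[
|\phi(a)|^2=1-\int_0^a|\phi(s)|^2\,ds .
\]
Therefore $c=-\frac12+i\theta$ for some $\theta\in\R$. The solutions $\Phi$ and $\Phi^\theta_{\R^2}$ then agree on simple loops, and both satisfy \eqref{eq:outer} with this function $\phi$.

\vspace{0.5em}
\noindent\textbf{Step 3: all loops.} We show that $\Psi=\Phi-\Phi^\theta_{\R^2}$ vanishes on regular loops, by induction on the number $n$ of crossings. The case $n=0$ is Step 2. Let $\ell$ have $n\ge1$ crossings, and base it at a point $x$ at maximal distance from the origin. It is tangent at $x$ to a circle that encloses it. Reversing $\ell$ if necessary, assume that it runs anticlockwise there.

Fix $C>|A(\ell)|$. For $0<r\le1$, let $\ell_r$ be the image of $\ell$ under the homothety of centre $x$ and ratio $r$. Let $D_r$ be the round disc of area $C-r^2A(\ell)$ tangent to the circle at $x$ from outside. The loop $\partial D_r\,\ell_r$ has algebraic area $C$. Opening a thin neck at $x$ creates no crossing, so for any $r_0>0$ the family $(\partial D_r\,\ell_r)_{r_0\le r\le1}$ is a limit of exact deformations with $n$ crossings.

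Each sub-loop in \eqref{eq:MM} is a limit of regular loops with fewer than $n$ crossings. The right-hand side of \eqref{eq:MM} is thus the same for $\Phi$ and for $\Phi^\theta_{\R^2}$, and $\Psi(\partial D_r\,\ell_r)$ does not depend on $r$. It tends to $0$ as $r\to0$, by Step 2. At $r=1$ it equals $\phi(C-A(\ell))\Psi(\ell)$, by \eqref{eq:outer}. So $\Psi(\ell)=0$, and we conclude by density.
\end{proof}

\section{Concentration of Wilson loops under the Yang--Mills measure}\label{sec:conc}

We prove Theorem \ref{thm:conc}. Let $\Sigma$ be closed, of genus $g\ge1$ and area $T$. For matrices we write $\|X\|_2^2=\tr(X^*X)$, with the normalised trace. For a measure $\Qb$, we write $\Qb[f]$ for the integral of $f$. The metric on $G_N$ is a constant multiple of $N\operatorname{Tr}(X^*Y)$. Hence the functions $h\mapsto\tr h$ and $h\mapsto\|h-1\|_2$ are $C/N$-Lipschitz.

\subsection{Simple loops and equicontinuity}

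Let $D$ be a disc of area $a\le T/2$. By \cite[Corollary 4.3]{DL1}, the law of $H_{\partial D}$ has a density with respect to the heat kernel measure at time $a$, bounded by the ratio of partition functions $Z_{g,T-a}/Z_{g,T}$. This ratio is at most $Z_{g,T/2}$, which is bounded in $N$ \cite{DL1}.

Under the heat kernel measure, the mean of $\|h-1\|_2^2$ is at most $Ca$, and the mean of $\tr h$ tends to $e^{-a/2}$ \cite{Lev17}. Since $G_N$ has non-negative Ricci curvature, an $L$-Lipschitz function exceeds its mean by $r$ with probability at most $e^{-cr^2/(aL^2)}$ \cite[Chapter 5]{BGL}. Therefore
\begin{equation}\label{eq:tail}
\Pb_N\big(\|H_{\partial D}-1\|_2\ge C\sqrt a+r\big)\le Ce^{-cN^2r^2/a}
\end{equation}
uniformly in $N$, $D$ and $r>0$. Likewise, for fixed $D$ and $r>0$,
\begin{equation}\label{eq:simple}
\limsup_{N\to\infty}N^{-2}\log\Pb_N\big(|W_{\partial D}-e^{-a/2}|\ge r\big)<0 .
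\end{equation}

Let $\mathcal Q$ be the set of pairs $(N,\Qb)$ where $\Qb$ is a probability measure with $d\Qb/d\Pb_N\le e^{N^2}$. Put
\[
\varrho(\ell,\ell')=\sup_{(N,\Qb)\in\mathcal Q}\Qb\big[|W_\ell-W_{\ell'}|\big].
\]

\begin{lem}\label{lem:equi}
If $\ell_n\to\ell$, then $\varrho(\ell_n,\ell)\to0$.
\end{lem}

\begin{proof}
We use L\'evy's extension theorem \cite[Theorem 3.3.1]{Lev10}. It concerns a multiplicative function $H$ on piecewise geodesic paths, with values in a group carrying a complete bi-invariant metric $d$. If $d(1,H_{\partial D})\le K\sqrt{|D|}$ for all small discs with short piecewise geodesic boundary, then $H$ extends to rectifiable paths, continuously for convergence with fixed endpoints.

Apply this to the product over $\mathcal Q$ of the groups of $G_N$-valued random variables, with metric $\sup_{\mathcal Q}\Qb[\|h-h'\|_2^2]^{1/2}$. The hypothesis follows by integrating \eqref{eq:tail}, multiplied by $e^{N^2}$. In each coordinate, the extension agrees with the holonomy process, since the latter is continuous in probability. Moving base points are handled by conjugating with short geodesics.
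\end{proof}

\subsection{Configurations of zero cost}

View $W=(W_\ell)_\ell$ as a random point of the compact space $\mathcal X=\{|z|\le1\}^{\Ld(\Sigma)}$, with the product topology. Say that $\Phi\in\mathcal X$ has \emph{zero cost} if, for every basic neighbourhood $U$ of $\Phi$,
\[
\limsup_{N\to\infty}N^{-2}\log\Pb_N(W\in U)=0 .
\]

\begin{prop}\label{prop:zero}
Every point of zero cost is a solution of the Makeenko--Migdal equations.
\end{prop}

\begin{proof}
Let $\Phi$ have zero cost. For a finite set $S$ of loops, put
\[
q=\sum_{\gamma\in S}|W_\gamma-\Phi(\gamma)|^2,\qquad\chi=e^{-N^2q},\qquad d\Qb_N^S=\frac{\chi}{\Pb_N[\chi]}\,d\Pb_N .
\]
Since $\Pb_N[\chi]\ge e^{-\delta N^2}\Pb_N(q<\delta)$ for all $\delta>0$, we have $\Pb_N[\chi]=e^{-o(N^2)}$ along a subsequence depending on $S$. Along it, $(N,\Qb_N^S)\in\mathcal Q$ eventually, and $q\to0$ in $\Qb_N^S$-probability.

The algebraic identities and the positivity in the definition of a state hold for $W$, and each involves finitely many loops, so they hold for $\Phi$. Taking $S=\{\ell,\ell'\}$ gives $|\Phi(\ell)-\Phi(\ell')|\le\varrho(\ell,\ell')$. By Lemma \ref{lem:equi}, $\Phi$ is a state.

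Fix an exact deformation $(\ell_t)$, and let $R(\Phi)$ be the difference of the two sides of \eqref{eq:MM}. The loops $\ell_t$ and $\ell_t^{v,\pm}$ form a compact family. Given $\delta>0$, choose a finite set $S$ of regular loops such that each member of this family is within $\varrho$-distance $\delta$ of a loop in $S$. Choose $S$ generic, so that $\ell_t$ and the loops of $S$ are in general position for all but finitely many $t$. Along the subsequence above,
\begin{equation}\label{eq:approx}
\limsup_N\big|\Qb_N^S[R(W)]-R(\Phi)\big|\le C\delta ,
\end{equation}
where $C$ depends only on the deformation.

Away from the exceptional times, $F=\Pb_N[W_{\ell_t}\chi]$ is a smooth function of the face areas of a map containing $\ell_t$ and $S$. We use the finite $N$ Makeenko--Migdal equation of \cite{DGHK}, recalled in \cite[Appendix]{DL2}. It applies to any smooth function $f$ of Wilson loops that go straight through a four-valent vertex. It states that the alternating sum of the derivatives of $\Pb_N[f]$ in the four adjacent areas is $-\Pb_N[\nabla^{e_1}\cdot\nabla^{e_2}f]$, where the gradients are taken in the holonomies of two consecutive edges at the vertex. Take $f=W_{\ell_t}\chi$.
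\begin{itemize}
\item At a crossing $v$ of $\ell_t$, the function $\chi$ does not depend on these edges. By the trace identities for $G_N$ \cite[Appendix]{DL2}, the alternating sum $J_v$ of Section \ref{sec:app} equals
$\Pb_N\big[\big(W_{\ell_t^{v,+}}W_{\ell_t^{v,-}}+O(1/N)\big)\chi\big]$, with a uniform error term.
\item At a crossing of $\ell_t$ with a loop of $S$, one gradient falls on $W_{\ell_t}$ and has norm $O(1/N)$. The other falls on $\chi$ and has norm at most $CN\sqrt q\,\chi$. The alternating sum is therefore $O(\Pb_N[\sqrt q\,\chi])$.
\end{itemize}
The number of crossings is bounded in $t$. Insert these expressions in \eqref{eq:abel}, integrate over $t$ and divide by $\Pb_N[\chi]$. This gives
\[
\big|\Qb_N^S[R(W)]\big|\le C_S\Big(\frac1N+\Qb_N^S[\sqrt q]\Big),
\]
which tends to $0$ along the subsequence. By \eqref{eq:approx}, $|R(\Phi)|\le C\delta$ for every $\delta>0$.
\end{proof}

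\begin{proof}[Proof of Theorem \ref{thm:conc}]
By Proposition \ref{prop:zero} and Theorem \ref{thm:main}, a point of zero cost is some $\Phi^\theta_\Sigma$. By \eqref{eq:simple}, its value on small discs is $e^{-a/2}$, so $\theta=0$. Hence each point of the compact set $\{\Phi\in\mathcal X:|\Phi(\ell)-\Phi^0_\Sigma(\ell)|\ge\varepsilon\}$ has a neighbourhood whose probability is at most $e^{-cN^2}$ for some $c>0$ and all large $N$. Finitely many of these neighbourhoods cover the set.
\end{proof}

\section{Appendix: area derivatives and exact deformations}\label{sec:app}

Let $(\ell_t)$ be an exact deformation, and draw $\ell_t$ in a map, possibly together with fixed loops in general position. Let $F$ be a quantity attached to these loops which is a $C^1$ function of the face areas and is unchanged by refining the map. For an edge $e$ of $\ell_t$, let $\Delta_e$ be the derivative of $F$ in the area of the face on its left, minus the derivative in the area of the face on its right. Then
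\[
\frac{dF}{dt}=\sum_{e}\dot A(e)\,\Delta_e,\qquad\text{with}\qquad\sum_e\dot A(e)=0 .
\]

Draw a crossing $v$ of $\ell_t$ with both strands pointing upwards, and set
\[
J_v=(\partial_{\mathrm{top}}+\partial_{\mathrm{bottom}}-\partial_{\mathrm{left}}-\partial_{\mathrm{right}})F,
\]
where the derivatives are in the areas of the four adjacent faces. Along the loop, $\Delta_e$ jumps by $-J_v$ on entering $\ell_t^{v,+}$ and by $J_v$ on leaving it. At a crossing $w$ with a fixed loop, it jumps by $\pm J_w$, the corresponding alternating sum. It does not jump at any other vertex. Summation by parts gives
\begin{equation}\label{eq:abel}
\frac{dF}{dt}=-\sum_v\dot A(\ell_t^{v,+})\,J_v+\sum_wc_wJ_w,\qquad|c_w|\le\sum_e|\dot A(e)| .
\end{equation}
For $F=\Phi(\ell_t)$, the usual Makeenko--Migdal equation is $J_v=\Phi(\ell_t^{v,+})\Phi(\ell_t^{v,-})$, and \eqref{eq:abel} integrates to \eqref{eq:MM}.

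\end{document}
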